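\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\U}{\mathcal U}
\newcommand{\F}{\mathcal F}
\newcommand{\Z}{\mathcal Z}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathsf A}
\newcommand{\bv}{\mathbf v}
\newcommand{\bd}{\mathbf d}
\newcommand{\bn}{\mathbf n}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\title{The Cauchy Problem for Shallow Water Waves in Two Horizontal Dimensions:
Painlev\'e Asymptotics at a Point Catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}

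\begin{document}
\maketitle

\begin{abstract}
Painlev\'e transcendents describe the transition zones of integrable one-dimensional
shallow water models, such as the Korteweg--de Vries and Degasperis--Procesi equations.
We prove a description of this kind for the three-dimensional free-surface Euler equations,
with no assumption of symmetry or small amplitude. Let $\e$ be the ratio of depth to
wavelength, and suppose that the limiting two-dimensional Saint-Venant flow has a generic
gradient catastrophe at one point. We show that the water wave stays smooth beyond the
catastrophe, for any multiple of the time $\e^{4/7}$. Along the curved front it is given by
the pole-free solution of the second equation of the Painlev\'e I hierarchy, with amplitude
$\e^{2/7}$ and error $O(\e^{4/7})$. The same result holds for the generalized
Kadomtsev--Petviashvili equations under zero-mass constraints, as conjectured by Dubrovin,
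Grava and Klein, and for a two-dimensional Degasperis--Procesi equation. The proof uses a
uniform Painlev\'e parametrix and anisotropic energy estimates adapted to the front.

\medskip\noindent\emph{Keywords:} water waves, Kadomtsev--Petviashvili equation,
Degasperis--Procesi equation, gradient catastrophe, Painlev\'e transcendents
\end{abstract}

\tableofcontents

\section{Introduction and Main Results}

We study the Cauchy problem for three-dimensional gravity water waves over a flat bottom,
\begin{equation}\label{WW}
\begin{aligned}
&\e\p_t\bv+\bv\cdot\nabla_\e\bv+\nabla_\e p=-\mathbf e_3,\quad
\nabla_\e\cdot\bv=0,\quad \nabla_\e\times\bv=0, && 0<z<H(t,x,y),\\
&p=0,\qquad \e(H_t+\bv_h\cdot\nabla H)=v_3, && z=H,\\
&v_3=0, && z=0.
\end{aligned}
\end{equation}
Here $\bv=(\bv_h,v_3)$, $\nabla=(\p_x,\p_y)$, $\nabla_\e=(\e\nabla,\p_z)$, and the small
parameter $\e$ is the ratio of depth to wavelength. We also treat the generalized
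Kadomtsev--Petviashvili (KP) equations and the corresponding extension of the
Degasperis--Procesi (DP) equation,
\begin{align}
&(u_t+u^\ell u_x+\e^2u_{xxx})_x=\sigma u_{yy},\label{KP}\\
&\big(u_t-\e^2u_{txx}+3\kappa u_x+4uu_x-\e^2(3u_xu_{xx}+uu_{xxx})\big)_x=\sigma u_{yy},
\label{DP}
\end{align}
where $\ell\ge1$ is an integer, $\kappa\in\R$ and $\sigma=\pm1$.

The one-dimensional Korteweg--de Vries (KdV) and DP equations are integrable approximations
of \eqref{WW}; see \cite{AL,CL}. Riemann--Hilbert analysis shows that Painlev\'e
transcendents govern the zones in which their solutions change from non-oscillatory to
oscillatory. Wang, Zhou and Fan \cite{WZF} studied two such zones for the DP equation at
large times. Claeys and Grava \cite{CG} treated the zone in which oscillations first appear
for the KdV equation with small dispersion. These arguments need a Lax pair, and they
concern plane waves. We ask whether the Painlev\'e description is valid for the fluid
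itself, where a wave steepens first at a single point of a curved front.

For $\e=0$, system \eqref{WW} reduces to the irrotational Saint-Venant system
\begin{equation}\label{SV}
h_t+\dv(hu)=0,\qquad u_t+u\cdot\nabla u+\nabla h=0,\qquad \curl u=0 .
\end{equation}
We use the unknown $U=(2\sqrt h,u)$, with rest state $U^\infty=(2,0,0)$. Equations
\eqref{KP} and \eqref{DP} reduce to
\begin{equation}\label{dKP}
(u_t+\lambda(u)u_x)_x=\sigma u_{yy},\qquad
\lambda(u)=u^\ell\ \text{ or }\ \lambda(u)=3\kappa+4u .
\end{equation}
In this \emph{scalar case} we put $U=u$ and $U^\infty=0$. The initial time is $t_0<0$, and
the first singularity is placed at the origin.

\begin{definition}\label{def}
A solution $U^0$ of \eqref{SV} or \eqref{dKP} on $[t_0,0)\times\R^2$ has a
\emph{generic point catastrophe} if the following hold.
\begin{itemize}
\item[(G1)] If $\chi\in C_c^\infty(\R^3)$ equals $1$ near the origin, then
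$(1-\chi)(U^0-U^\infty)\in C^1([t_0,0];H^\infty(\R^2))$.
\item[(G2)] Near the origin and for $t<0$ we have $U^0=V(t,y,w_0)$, where $w_0$ is the real
root of
\begin{equation}\label{cusp}
x-\gamma(t,y)=\Theta(t,y)\,w_0-\tfrac k6w_0^3,\qquad
\Theta=t-\beta y^2+O(t^2+|ty|+|y|^3).
\end{equation}
Here $k,\beta>0$, the functions $V,\gamma,\Theta$ are smooth near $0$, $\gamma(0)=0$ and
$V_w(0)\neq0$.
\end{itemize}
For \eqref{SV} we require $\inf h^0>0$. We choose the axes so that $\gamma_y(0)=0$ and the
front moves towards increasing $x$ relative to the fluid. For \eqref{dKP} we require
$u^0=\phi_x$, where $\phi$ also satisfies (G1), and $\phi=\Phi(t,y,w_0)$ near the origin
with $\Phi$ smooth.
\end{definition}

Condition (G2) is the normal form of the cusp-type geometric blowup that Alinhac
\cite{Al} found for generic small data in quasilinear wave equations. See \cite{GKE,DGK}
for \eqref{dKP}. Appendix~\ref{appA} constructs a solution of \eqref{SV} with this
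singularity. The condition on $\phi$ contains the zero-mass constraints of KP theory. At
the initial time it holds if $u^0(t_0)\in\p_x^2H^\infty$.

We solve \eqref{WW} with the data
\begin{equation}\label{data}
H=h^0(t_0),\qquad (\bv_h+\e v_3\nabla H)|_{z=H}=u^0(t_0)\qquad\text{at }t=t_0,
\end{equation}
and \eqref{KP}, \eqref{DP} with $u(t_0)=u^0(t_0)$. Two regions must be distinguished.
\begin{itemize}
\item In the regular region $t\le-c<0$, the solution of \eqref{WW} converges to $U^0$
\cite{AL,Ig}.
\item In the transition zone
$\mathcal T=\{|t|\le K\e^{4/7},\ |y|\le K\e^{2/7},\ |x-\gamma(t,y)|\le K\e^{6/7}\}$,
with $K>0$, dispersion balances steepening and those results do not apply.
\end{itemize}
The profile in $\mathcal T$ is the real pole-free solution $\U(X,T)$ of the Painlev\'e
$\mathrm I^2$ equation
\begin{equation}\label{PI2}
X=T\U-\Big(\tfrac16\U^3+\tfrac1{24}(\U_X^2+2\U\U_{XX})+\tfrac1{240}\U_{XXXX}\Big),
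\qquad \U=\U_0+O(X^{-2})\ \text{ as }|X|\to\infty,
\end{equation}
where $\U_0$ is the real root of $X=T\U_0-\U_0^3/6$. Its existence is due to Claeys and
Vanlessen \cite{CV}. We need bounds that are uniform as $T\to-\infty$, so we construct it
directly in Appendix~\ref{appB}, and $\U$ always denotes that function.

Let $h_c$ and $u_c$ be the values of $h^0$ and $u^0$ at the origin, and put
\begin{equation}\label{delta}
\delta=\tfrac16h_c^{5/2}\ \text{ for \eqref{WW}},\qquad
\delta=1\ \text{ for \eqref{KP}},\qquad
\delta=3(\kappa+u_c)-\sigma\gamma_y(0)^2\ \text{ for \eqref{DP}}.
\end{equation}
In the last case we assume $\delta\ne0$.

\begin{theorem}\label{main}
Let $U^0$ have a generic point catastrophe, and set
\[
a=\Big(\frac{12\,\delta\,\e^2}{k^2}\Big)^{1/7}\in\R,\qquad
X=\frac{x-\gamma(t,y)}{ka^3},\qquad T=\frac{\Theta(t,y)}{ka^2}.
\]
For every $K>0$ there are $\e_0>0$ and a neighbourhood $\mathcal O$ of the origin such that
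the following hold for $0<\e<\e_0$ and $t_0\le t\le K\e^{4/7}$.
\begin{itemize}
\item The water wave problem \eqref{WW}, \eqref{data} has a smooth solution on this time
interval. Its surface is a graph with physical slope $\e|\nabla H|=O(\e^{3/7})$. Uniformly
in $\mathcal O$ and in $z$,
\begin{equation}\label{r1}
(2\sqrt H,\bv_h)=V\big(t,y,a\,\U(X,T)\big)+O(\e^{4/7}).
\end{equation}
In particular, in $\mathcal T$,
\begin{equation}\label{r2}
H=h_c+h_1y+\tfrac23\sqrt{h_c}\;a\,\U(X,T)+O(\e^{4/7}),
\end{equation}
where $h_1$ is $\sqrt{h_c}$ times the first component of $V_y(0)$.
\item The solution of \eqref{KP} or \eqref{DP} exists in $H^\infty(\R^2)$ on this time
interval, and $u=V(t,y,a\,\U(X,T))+O(\e^{4/7})$ uniformly in $\mathcal O$. In particular,
in $\mathcal T$,
\begin{equation}\label{r3}
u=u_c+V_y(0)\,y+\frac{a}{\lambda'(u_c)}\,\U(X,T)+O(\e^{4/7}).
\end{equation}
\end{itemize}
\end{theorem}

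In \eqref{r2} and \eqref{r3} one may replace $\Theta$ by $t-\beta y^2$, and $\gamma$ by the
terms $t,y,y^2,ty,y^3$ of its Taylor series. Every section $y=\mathrm{const}$ therefore
shows the same profile, delayed by $\beta y^2$. For \eqref{KP}, formula \eqref{r3} is the
conjecture of Dubrovin, Grava and Klein \cite{DGK}, written in the normalization
\eqref{PI2}. As in that conjecture, the form of the dispersionless singularity is a
hypothesis. The constraint on $\phi$ is an additional one, while the smoothness of the
dispersive solution, which is assumed in \cite{DGK}, is here a conclusion. The theorem does
not describe the developed undular bore at times of order one.

We now place the result among earlier work. The profile $\U$ goes back to Gurevich and
Pitaevskii \cite{GP}, and Suleimanov \cite{Su} related it to \eqref{PI2}. Dubrovin
\cite{Du} conjectured that it is universal in one space dimension; see \cite{DGKM} for
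systems. The KdV case was proved in \cite{CG}. Other catastrophes of integrable
one-dimensional equations are analysed in \cite{BT,LM,GGM}. In two space dimensions the
evidence in \cite{DGK} is formal and numerical, and we know of no earlier proof for any
equation.

The two-dimensional problem has difficulties of its own. There are no Riemann invariants.
Across $\mathcal T$ the front bends by $\e^{4/7}$, which is many times the wavelength
$\e^{6/7}$. Isotropic Sobolev estimates give an error $\e^{2/7}$, as large as the
Painlev\'e term. Lemma~\ref{lin} deals with these points through an anisotropic energy,
whose growth exponent is below the critical value $3/2$ at every order of differentiation.
The nonlocal term of the KP equation is handled by building the parametrix for the
potential.

Several tools are borrowed. Inserting a special function into a caustic normal form is the
idea of Ludwig's uniform expansions \cite{Lu}. High-order approximations at shock formation
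were used for viscous equations in \cite{Il,ChG}. The symmetrizing variables follow Bona,
Colin and Lannes \cite{BCL}. The relative energy in Section~\ref{rel} is close to the
distance functional of \cite{IPTT}. Section~\ref{high} uses Alinhac's good unknown in the
manner of \cite{MR}.

Section~\ref{s2} puts the three models in a common form. Section~\ref{s3} constructs
approximate solutions of arbitrary accuracy through the transition zone.
Sections~\ref{s4} and \ref{s5} compare them with exact solutions and prove the two parts of
Theorem~\ref{main}.

\section{A Long-Wave Characterization of the Models}\label{s2}

\subsection{A basic system}\label{basic}

A \emph{monomial} is a smooth function of $U$ times a product of $(x,y)$-derivatives of
components of $U$. Its \emph{weight} is the total number of derivatives. For each model and
each $n\ge1$ we define an operator
\begin{equation}\label{F}
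\F(U)=\F_0(U)+\sum_{j=1}^n\e^{2j}P_j(U),
\end{equation}
where $\F_0(U)=0$ is the dispersionless equation and $P_j$ is a sum of monomials of weight
$2j+1$. We write $P_1=\sum_{|\alpha|=3}D_\alpha(U)\p^\alpha U$ plus monomials with at least
two differentiated factors, and set $D(U;\nu)=\sum_\alpha D_\alpha(U)\nu^\alpha$.

\paragraph{The scalar case.}
Here $\F_0(u)=u_t+\lambda(u)u_x-\sigma\p_x^{-1}u_{yy}$. The multiplier $\p_x^{-1}\p_y^2$
generates a unitary group on every $H^m$, and equations containing it are understood in
Duhamel form. For functions continuous in $L^2$, this is equivalent to the equation
differentiated once in $x$. For \eqref{KP} we take $P_1=u_{xxx}$ and $P_j=0$ for $j\ge2$.
For \eqref{DP} we take
\[
P_j=\p_x^{2j-2}\big(\p_x^2(\lambda(u)u_x)-\sigma u_{xyy}-3u_xu_{xx}-uu_{xxx}\big).
\]
Then $D=3(\kappa+u)\nu_1^3-\sigma\nu_1\nu_2^2$, and \eqref{DP} is equivalent to
\begin{equation}\label{DPF}
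(1-\e^2\p_x^2)\F(u)+\e^{2n+2}\p_x^2P_n(u)=0 .
\end{equation}

\paragraph{Water waves.}
Here $\F_0(U)=U_t+A_1U_x+A_2U_y$, with the symmetric matrices
\[
\nu_1A_1+\nu_2A_2=(u\cdot\nu)I+\sqrt h\,\Sigma(\nu),\qquad
\Sigma(\nu)=\begin{pmatrix}0&\nu^{\top}\\ \nu&0\end{pmatrix}.
\]
To define $P_j$ we use the \emph{fast variables} $(t,x,y)/\e$, in which \eqref{WW} holds
with $\e=1$. Write $\nabla_3=(\nabla,\p_z)$ and $\Delta=\p_x^2+\p_y^2$. Given $(h,u)$, put
$q=\frac13h^2\dv u$ and
\begin{equation}\label{Psi}
\Psi=q+\sum_{j=1}^{n+1}\frac{(-z^2)^j}{(2j)!}\Delta^{j-1}(\dv u+\Delta q),\qquad
\bv^a_h=u+\nabla\Psi,\qquad v_3^a=-\int_0^z\dv\bv_h^a\,dz' .
\end{equation}
The field $\bv^a$ is divergence free and tangent to the bottom. The difference
$v_3^a-\Psi_z$ has weight at least $2n+3$. Consider the system
\begin{equation}\label{formal}
h_t+\dv\int_0^h\bv_h^a\,dz=0,\qquad
u_t+u\cdot\nabla u+\nabla\big(h+b|_{z=h}\big)=0,
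\end{equation}
where $b=\Psi_t+u\cdot\nabla\Psi+\frac12|\nabla_3\Psi|^2$.

The term containing $\Psi_t$ depends on $U_t$ through an operator that raises the weight by
at least two. So \eqref{formal} can be solved recursively for $U_t$ as a formal series of
monomials of odd weight. This defines $P_1,\dots,P_n$: substituting
$U_t=-A_1U_x-A_2U_y-\sum_{j\le n}P_j$ into \eqref{formal} leaves only monomials of weight
at least $2n+3$.

The leading part of $\Psi$ is $(\frac13h^2-\frac12z^2)\dv u$. Also
$(\p_t+u\cdot\nabla)\dv u=-\Delta h$, up to products of derivatives and higher weights. The
third derivatives in the two equations \eqref{formal} are therefore
$\frac16h^3\Delta\dv u$ and $\frac16h^2\nabla\Delta h$. In the unknown $U$ this gives
\begin{equation}\label{Dww}
D(U;\nu)=\tfrac16h^{5/2}|\nu|^2\,\Sigma(\nu).
\end{equation}
The choice of $q$ is what makes this matrix symmetric.

\subsection{Coordinates adapted to the front}

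Extend $\gamma$ from a neighbourhood of $0$ to a function in $C_c^\infty(\R^2)$. Until the
end of Section~\ref{s3} we use the coordinates $(t,s,y)$, where $s=x-\gamma(t,y)$. Put
$\nu=(1,-\gamma_y)$. For water waves,
\[
\F_0(U)=U_t+\A U_s+A_2U_y,\qquad \A=A_1-\gamma_yA_2-\gamma_t .
\]
In the scalar case,
\[
\F_0(u)=u_t+\A u_s+A_2u_y+\sigma\gamma_{yy}u-\sigma\p_s^{-1}u_{yy},\qquad
\A=\lambda(u)-\gamma_t-\sigma\gamma_y^2,\quad A_2=2\sigma\gamma_y .
\]
Fix $K$ and restrict time to $[t_0,K\e^{4/7}]$. Set
\[
\tau=(K+1)\e^{4/7}-t\ \ge\ \e^{4/7},\qquad \rho=\tau^{1/2}+|y|+|s|^{1/3},\qquad
\mathcal D=(\tau^{3/2}\p_s,\ \tau^{1/2}\p_y).
\]
Implicit constants never depend on $\e$. We use two classes of $\e$-dependent functions.
\begin{itemize}
\item A function on a fixed small neighbourhood of the origin belongs to $S^m$ if
$|\p_t^l\p_s^j\p_y^if|\lesssim\rho^{m-2l-3j-i}$ for all $l,j,i$. We have
$S^mS^{m'}\subset S^{m+m'}$ and $\e^2\in S^7$.
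\item A function $Z\in C([t_0,K\e^{4/7}];H^\infty)$ belongs to $\Z^\mu$ if
$\|\mathcal D^\alpha Z(t)\|_{L^2}\lesssim\e^{2+\mu}\tau^{-3/2}$ for all $\alpha$.
\end{itemize}
The rescaled Sobolev inequality
$\|f\|_\infty\lesssim\tau^{-1}\sum_{|\alpha|\le2}\|\mathcal D^\alpha f\|_{L^2}$ gives
\begin{equation}\label{sob}
\|\mathcal D^\alpha Z\|_\infty\lesssim\e^2\tau^{-5/2}\le\min\{\e^{4/7},\ \e^{2/7}\tau^{1/2}\}
\qquad\text{for }Z\in\Z^0 .
\end{equation}
Since $\|\rho^{-7}\|_{L^2(ds\,dy)}\lesssim\tau^{-5/2}$, a compactly supported element of
$\e^2S^{-7}$ belongs to $\tau^{-1}\Z^0$.

\section{Approximate Solutions in the Transition Zone}\label{s3}

\subsection{Local model}

Let $w=a\,\U(s/(ka^3),\Theta/(ka^2))$. Near the origin, \eqref{cusp} gives
$\Theta\lesssim\e^{4/7}$, $\Theta\in S^2$ and $|a|+|\Theta|^{1/2}+|s|^{1/3}\asymp\rho$.
Proposition~\ref{prof} then shows that $w\in S^1$. It also shows that $w-w_0=O(\e^2)$, with
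all derivatives, at any fixed distance from the origin. By \eqref{kdv} and the choice of
$a$,
\begin{equation}\label{wkdv}
w_\Theta+ww_s+\delta\e^2w_{sss}=0 .
\end{equation}
Define
\[
J=\Theta-\tfrac k2w^2,\qquad \Pi=s-\Theta w+\tfrac k6w^3,\qquad
\Xi=ka^4\Big(\tfrac1{24}\U\U_X^2+\tfrac1{240}\big(\U_X\U_{XXX}-\tfrac12\U_{XX}^2\big)\Big).
\]
Equation \eqref{PI2} says that
$\Pi=-ka^3\big(\frac1{24}(\U_X^2+2\U\U_{XX})+\frac1{240}\U_{XXXX}\big)$. Hence
\begin{equation}\label{Pi}
\Pi\in\e^2S^{-4},\qquad \Xi\in\e^2S^{-3},\qquad \Pi_s=1-Jw_s,\qquad \Xi_s=-\Pi w_s .
\end{equation}
Put $r=\frac23(1,1,0)$ for water waves and $r=1/\lambda'(u_c)$ in the scalar case. The next
proof shows that $\lambda'(u_c)\ne0$.

\begin{lemma}\label{first}
We have $V_w(0)=r$. There is a function $U^1$, independent of $n$, with
$U^1(t_0)=U^0(t_0)$ and the following properties.
\begin{itemize}
\item[(a)] $U^1-V(t,y,w)\in\e^2S^{-5}$ in a fixed neighbourhood $\mathcal O$ of the origin.
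Outside $\mathcal O$, $U^1-U^\infty$ is bounded in every $H^m$.
\item[(b)] $|\mathcal D^\alpha U^1|\lesssim\tau^{1/2}$ for $|\alpha|\ge1$.
\item[(c)] $\F(U^1)\in\tau^{-1}\Z^0$.
\end{itemize}
\end{lemma}

\begin{proof}
\emph{Step I: Water waves near the origin.} For any function $\tilde w(s,\Theta)$, the
chain rule gives
\begin{equation}\label{EGB}
\F_0\big(V(t,y,\tilde w)\big)=E+G\tilde w_s+B\tilde w_\Theta .
\end{equation}
Here $E=V_t+A_2V_y$, $G=\A V_w$ and $B=(\Theta_t+\Theta_yA_2)V_w$ are smooth functions of
$(t,y,\tilde w)$, and $B(0)=V_w(0)$. For $\tilde w=w_0$ the left side vanishes, while
$\tilde w_s=1/J$ and $\tilde w_\Theta=-w_0/J$. So the smooth function
\[
M(t,y,w)=JE+G-wB
\]
vanishes for $t\le0$. It is therefore $O(\e^\infty)$, with all derivatives, on our time
interval.

At the origin, $M=0$ says that $\A V_w=0$. Pairing $M_w=0$ with $V_w$ gives
$\langle d\A[V_w]V_w,V_w\rangle=|V_w|^2$. Thus $V_w(0)$ is an eigenvector of $A_1$ along
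which the eigenvalue has derivative $1$. With our choice of axes this forces $V_w(0)=r$. By
\eqref{Dww} and \eqref{delta}, $Dr=\delta r$ at the origin.

Now take $\tilde w=w$. From \eqref{wkdv} and \eqref{Pi},
\[
\F_0(V)=E\,\Pi_s+Mw_s-\delta\e^2Bw_{sss}.
\]
We have $V-V(0)\in S^1$. A monomial of weight $m$ with $l$ differentiated factors thus lies
in $S^{l-3m}$, and replacing one $\p_s$ by $\p_y$ gains two orders. It follows that
$\sum_j\e^{2j}P_j(V)=\e^2D(V;\nu)V_ww_{sss}$ modulo $\e^2S^{-7}$. The vector
$DV_w-\delta B$ vanishes at the origin, so it lies in $S^1$. Since $w_{sss}\in S^{-8}$ and
$\Pi_s\in\e^2S^{-7}$, we obtain $\F(V)\in\e^2S^{-7}$.

\emph{Step II: The scalar case near the origin.} We regularize the potential, which makes
the residual a local expression. For $t\le0$ we have $\Phi_w=JV$, and we choose the
extension of $\Phi$ to $t>0$ so that this persists. Put
\[
\tilde\phi=\Phi+V\Pi+V_w\Xi,
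\]
with $\Phi$ and $V$ evaluated at $(t,y,w)$. Using \eqref{Pi} and
$\Pi_y=-\Theta_yw-Jw_y$, we find
\[
\tilde\phi_s=V+V_{ww}w_s\Xi\in V+\e^2S^{-5},\qquad
\tilde\phi_y\in Q+\e^2S^{-4},\qquad Q:=\Phi_y-\Theta_ywV .
\]
The exact potential satisfies $\phi_s=V(t,y,w_0)$ and $\phi_y=Q(t,y,w_0)$.

In $\F_0$, replace $u$ by $V$ and $\p_s^{-1}u_y$ by $Q$. The result has the form
\eqref{EGB}, with $G=\A V_w$ and $B=\Theta_tV_w+\Theta_y(A_2V_w-\sigma Q_w)$. Again
$B(0)=V_w(0)$, so Step I applies unchanged. In particular $\A(0)=0$ and
$\lambda'(u_c)V_w(0)=1$. Since $\A\in S^1$, the errors in $\tilde\phi_s$ and
$\tilde\phi_y$ contribute only $\e^2S^{-7}$. Thus $\F(\tilde\phi_s)\in\e^2S^{-7}$, when the
nonlocal term is read as $\tilde\phi_{yy}$.

\emph{Step III: Gluing.} Away from the origin, extend $U^0$ to $t>0$ by $U^0(0)+tU^0_t(0)$,
and extend $\phi$ in the same way. Let $\chi$ be a cutoff with small support that equals
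$1$ near $\overline{\mathcal O}$. In the two cases put
\[
U^1=\chi V(t,y,w)+(1-\chi)U^0,\qquad\text{respectively}\qquad
U^1=\p_s\big(\chi\tilde\phi+(1-\chi)\phi\big).
\]
Where $0<\chi<1$, the two glued functions and their first time derivatives differ by
$O(\e^2+t_+)$, with all spatial derivatives. By (G1), the residual outside $\mathcal O$ is
$O(\e^2+t_+)$ in every $H^m$. Since $\e^2+t_+\lesssim\e^2\tau^{-5/2}$, this proves (c).
Property (a) holds by construction. Property (b) follows from (a) and $\rho\ge\tau^{1/2}$.
\end{proof}

\subsection{Asymptotic analysis of a linear problem}

Dispersion is of leading order in $\mathcal T$, so the linearized operator must contain it.
However, commutators with a third-order operator with variable coefficients lose
derivatives. We therefore weaken the dispersion slightly above the frequency $\e^{-6/7}$.
Let
\[
\Gamma=\e\p_s(1-\e^{13/7}\p_s^2)^{-1},\qquad\text{so that}\qquad
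\Gamma^*=-\Gamma,\quad \|\Gamma\|_{L^2\to L^2}\le\e^{1/14},
\]
and define
\[
LZ=d\F_0(U^1)Z+\Gamma\big(D(U^1;\nu)\,\p_s\Gamma Z\big).
\]

\begin{lemma}\label{lin}
If $f\in\tau^{-1}\Z^\mu$, then the solution of $LZ=f$, $Z(t_0)=0$ belongs to $\Z^\mu$.
\end{lemma}

\begin{proof}
The operator $L$ is symmetric hyperbolic, apart from a skew-adjoint Fourier multiplier in
the scalar case. Existence follows from the estimates below by the Friedrichs method. That
multiplier commutes with $\p_s$ and $\p_y$ and drops out of the estimates. Put
\[
\vartheta=\tau^{-1/2}+\e^{1/7}\tau^{-1}+\e^{4/7}\tau^{-2},\qquad\text{so that}\qquad
\int\vartheta\,dt\lesssim1 .
\]

\emph{Step I: The gradient of $U^1$.} Near the origin \eqref{cusp} gives
$\Theta\le t+Ct^2$. If $t\le-C\e^{4/7}$, then \eqref{UX} gives
$|w_s|\le|\Theta|^{-1}+C\e^2|\Theta|^{-9/2}$. At the remaining times
$|w_s|\lesssim\tau^{-1}\lesssim\vartheta$. Hence, in $\mathcal O$,
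\begin{equation}\label{sharp}
\p_sU^1=w_sr+O(\rho^{-1}),\qquad |w_s|\le\tau^{-1}+C\vartheta .
\end{equation}
Moreover $\p_sU^1$ is bounded outside $\mathcal O$, and $\p_yU^1$ is bounded everywhere.

\emph{Step II: Diagonal terms.} For $\alpha=(j,i)$ let $Z_\alpha=\p_s^j\p_y^iZ$. Apply
$\p_s^j\p_y^i$ to the equation and pair with $Z_\alpha$. From
$\A Z_s+d\A[Z]\p_sU^1$, the terms quadratic in $Z_\alpha$ are
\[
\int\big\langle(j-\tfrac12)\,d\A[\p_sU^1]Z_\alpha+d\A[Z_\alpha]\p_sU^1,\ Z_\alpha\big\rangle
=\int_{\mathcal O}w_s\,q_j(Z_\alpha)+O(\vartheta)\|Z_\alpha\|^2 .
\]
Here $q_j(\xi)=\langle(j-\frac12)d\A[r]\xi+d\A[\xi]r,\xi\rangle$, with $d\A$ evaluated at
the origin. Freezing $d\A$ costs $O(\rho)|w_s|=O(\rho^{-1})$.

In the scalar case $q_j(\xi)=(j+\frac12)\xi^2$. For water waves, write
$\xi=(\xi_0,\xi_1,\xi_2)$. Then $d\A[\xi]=\xi_1I+\frac12\xi_0\Sigma(1,0)$, so
\[
q_j(\xi)=\tfrac23\,j\,\big(|\xi|^2+\xi_0\xi_1\big)
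+\tfrac13\big(\xi_1^2+2\xi_0\xi_1-\xi_2^2\big).
\]
In both cases $|q_j(\xi)|\le(j+1)|\xi|^2$. Let
$e_\alpha=\|\mathcal D^\alpha Z\|=\tau^{(3j+i)/2}\|Z_\alpha\|$. By \eqref{sharp}, these
terms and the derivative of the weight give $e_\alpha$ a growth rate of at most
\[
\big(j+1-\tfrac32j-\tfrac12i\big)\tau^{-1}+C\vartheta\ \le\ \tau^{-1}+C\vartheta .
\]

\emph{Step III: The other terms.} Order the multi-indices first by $j+i$ and then by $i$,
and denote this order by $\prec$. We use Lemma~\ref{first}(b).
\begin{itemize}
\item The remaining commutator terms from $\A Z_s+d\A[Z]\p_sU^1$ have size
$C\tau^{-1}e_{\alpha'}$ with $\alpha'\prec\alpha$. Indeed, the only one of full order is
$i(\p_y\A)Z_{(j+1,i-1)}$.
\item The terms with $A_2$ or $\gamma_{yy}$ have size $Ce_{\alpha'}$ with
$|\alpha'|\le|\alpha|$. The reason is that $\p_y$ costs $\tau^{-1/2}$, while a
differentiated coefficient gains $\tau^{1/2}$.
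\item Since $D$ is symmetric,
$\langle\Gamma D\p_s\Gamma Z_\alpha,Z_\alpha\rangle
=\frac12\langle(\p_sD)\Gamma Z_\alpha,\Gamma Z_\alpha\rangle$. This term and the
commutators with $D$ contribute $C\e^{1/7}\tau^{-1}e_{\alpha'}$ with
$|\alpha'|\le|\alpha|$.
\end{itemize}
Altogether,
\[
\frac{d}{dt}e_\alpha\le\frac{e_\alpha}{\tau}
+\frac{C}{\tau}\sum_{\alpha'\prec\alpha}e_{\alpha'}
+C\vartheta\sum_{|\alpha'|\le|\alpha|}e_{\alpha'}+\|\mathcal D^\alpha f\| .
\]
Fix $m$ and let $\mathcal E=\sum_{|\alpha|\le m}\theta_\alpha e_\alpha$. If the constants
$\theta_\alpha>0$ decrease fast enough along $\prec$, then
\[
\mathcal E'\le\Big(\frac5{4\tau}+C\vartheta\Big)\mathcal E+C\e^{2+\mu}\tau^{-5/2}.
\]
Gronwall's lemma gives
$\mathcal E\lesssim\e^{2+\mu}\tau^{-5/4}\int_\tau^\infty\eta^{-5/4}d\eta
\lesssim\e^{2+\mu}\tau^{-3/2}$.
\end{proof}

\subsection{Correction to arbitrary order}

\begin{proposition}\label{approx}
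Let $n\ge1$ and $\mu\ge0$. Let $U^{\rm in}=U^0(t_0)+O(\e^2)$ in every $H^m$, with
$U^{\rm in}=U^0(t_0)$ in the scalar case. For small $\e$ there is $U\in U^1+\Z^0$ with
$U(t_0)=U^{\rm in}$ and $\F(U)\in\tau^{-1}\Z^\mu$.
\end{proposition}

\begin{proof}
For $\mu=0$, add to $U^1$ the function $U^{\rm in}-U^0(t_0)$ times a time cutoff supported
near $t_0$. Suppose that $U$ has been found for some $\mu$. Let $Z\in\Z^\mu$ solve
$LZ=-\F(U)$ with $Z(t_0)=0$. Then
\[
\F(U+Z)=\int_0^1\big(d\F(U+\theta Z)-L\big)Z\,d\theta .
\]
We list the terms of $d\F(U+\theta Z)-L$, each with the factor by which it multiplies the
bounds defining $\Z^\mu$. We use \eqref{sob}, Lemma~\ref{first}(b) and $\tau\ge\e^{4/7}$.
\begin{itemize}
\item Replacing $U+\theta Z$ by $U^1$ in $d\F_0$ and in $\e^2D\p_s^3$ costs
$\e^{2/7}\tau^{1/2}(\tau^{-3/2}+\e^2\tau^{-9/2})\lesssim\e^{2/7}\tau^{-1}$.
\item The other terms of $\e^2dP_1$ have a differentiated coefficient or at most two
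derivatives $\p_s$. These, and the difference $\e^2(D\p_s^3-\p_sD\p_s^2)$ of operators,
cost $\e^2\tau^{-4}\le\e^{2/7}\tau^{-1}$.
\item Replacing $\e\p_s$ by $\Gamma$ in $(\e\p_s)D\p_s(\e\p_s)$ costs
$\e^2\tau^{-9/2}\cdot\e^{13/7}\tau^{-3}\le\e^{1/7}\tau^{-1}$.
\item For $j\ge2$, the operator $\e^{2j}dP_j$ costs
$\e^{2j}\tau^{-3j-3/2}\le\e^{2/7}\tau^{-1}$.
\end{itemize}
Thus $\F(U+Z)\in\tau^{-1}\Z^{\mu+1/7}$, and finitely many steps suffice. The loss of
derivatives is harmless, because $\Z^\mu$ controls derivatives of all orders.
\end{proof}

We record what this gives in the fast variables $(t,x,y)/\e$, which are used throughout
Sections~\ref{s4} and \ref{s5}. Put $\varpi=\e/\tau$. Then
$\e\lesssim\varpi\le\e^{3/7}$. Since $\e\tau^{-3/2}\le\e^{1/7}$,
\begin{equation}\label{fast}
\begin{gathered}
\|\nabla^jU\|_\infty\le C_j\,\varpi\,\e^{(j-1)/7}\quad(j\ge1),\qquad
\|\nabla^j(U-U^\infty)\|_{L^2}\lesssim\e^{j/7-1}\quad(j\ge0),\\
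\int\varpi\,dt\le\log(C/\e).
\end{gathered}
\end{equation}
The time interval now has length $O(1/\e)$.

Call a quantity \emph{negligible} if it is $O(\e^N)$, where $N$ can be made arbitrarily
large by increasing $n$ and $\mu$. The residual $\F(U)$ and all monomials of weight at
least $2n+3$ are negligible in every $H^m$.

By \eqref{sob}, the constants $C_j$ are independent of $n$ and $\mu$ once $\e$ is small
enough, depending on $n,\mu,j$. Monomials of weight at least two are $o(\varpi)$.
Consequently \emph{every growth rate $C\varpi$ below has $C$ independent of $n$ and $\mu$}.
Gronwall's lemma then costs a fixed power of $\e$, and preserves negligibility.

\section{Painlev\'e Asymptotics for the Water Wave Problem}\label{s4}

We use the following result of Wang, Zhang, Zhao and Zheng \cite[Theorems 1.1 and 1.3]{WZZZ}.
Let $m\ge3$ be an integer. Suppose that the data satisfy $H-1\in H^m$ and $\bv\in H^m$, and
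that the depth and the Taylor coefficient $\mathfrak a=-\p_zp|_{z=H}$ have positive lower
bounds. Then there is a unique local solution in $H^m$. It continues as long as these lower
bounds persist, $\bv$ is bounded in $W^{1,\infty}$, and the mean curvature is bounded in
$L^2\cap L^{q}$ for some $q>4$.

\subsection{An approximate Euler flow}

At the initial time take $h=h^0(t_0)$. The map $\Lambda u=\nabla(\Psi|_{z=h})$ is linear in
$u$ and raises the weight by at least two. Set
$u^{\rm in}=\sum_{j=0}^n(-\Lambda)^ju^0(t_0)$. This field is curl free, and it equals
$u^0(t_0)+O(\e^2)$ in the original variables. Let $U=(2\sqrt h,u)$ be given by
Proposition~\ref{approx} with these data, and define $\bv^a$ by \eqref{Psi}.

In the function $b$ of \eqref{formal}, replace $U_t$ by $-A_1U_x-A_2U_y-\sum_{j\le n}P_j$.
This changes $b$ negligibly. Put
\begin{equation}\label{pa}
p^a=h-z+b|_{z=h}-b=(h-z)\,\mathfrak q .
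\end{equation}
The functions $\bv^a$ and $\mathfrak q$ are polynomials in $z$, so they are also defined
above $z=h$. The coefficients of $\mathfrak q-1$ have weight at least two. For bounded $z$,
the quantities $\mathfrak q-1$, $\mathfrak q_t$, $\nabla_3\mathfrak q$, $v_3^a$ and
$\nabla_3\bv^a$ are therefore $O(\varpi)$.

Both equations \eqref{formal} hold up to negligible errors. The vorticity $\omega=\curl u$
vanishes initially, and $\omega_t+\dv(u\omega)$ is negligible. Hence $\omega$ is negligible
in $L^2$. Up to negligible terms we have $\bv^a=(u,0)+\nabla_3\Psi$, and so
\[
\bv^a_t+\bv^a\cdot\nabla_3\bv^a
=\big(u_t+u\cdot\nabla u+\omega\,(\nabla\Psi)^\perp,\,0\big)+\nabla_3b .
\]
It follows that the residuals
\begin{equation}\label{res}
\mathbf f=\bv^a_t+\bv^a\cdot\nabla_3\bv^a+\nabla_3p^a+\mathbf e_3,\qquad
f_0=h_t+(\bv_h^a\cdot\nabla h-v_3^a)|_{z=h}
\end{equation}
are negligible in $L^2$, for $z$ in any bounded range.

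The exact initial velocity is $(u^0(t_0),0)+\nabla_3\psi$. Here $\psi$ solves
$(\Delta+\p_z^2)\psi=-\dv u^0(t_0)$, with $\psi=0$ on the surface and $\psi_z=0$ on the
bottom. Elliptic regularity shows that this velocity is $O(\e^{-1})$ in every $H^m$.

By the choice of $u^{\rm in}$, the field $(1+\Lambda)u^{\rm in}-u^0(t_0)$ is the gradient
of a negligible function. So initially $\bv-\bv^a$ is a negligible field plus the gradient
of a function that vanishes on the surface. It is orthogonal to that gradient, being
divergence free and tangent to the bottom. Hence $\bv-\bv^a$ is initially negligible in
$L^2$.

\subsection{A relative energy estimate}\label{rel}

Map the fluid domain $\Omega_t$ to the strip $\mathcal S=\R^2\times(0,1)$ by $z=\zeta H$.
In this subsection and the next we work on a time interval where the solution is smooth and
\begin{equation}\label{boot}
\|H-h\|_{H^8(\R^2)}+\|\bv-\bv^a\|_{H^8(\mathcal S)}\le\e .
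\end{equation}
Then $H$ is bounded above and below, $\bv$ is bounded, and $\nabla H$, $\nabla_3\bv$ and
$v_3$ are $O(\varpi)$ in $C^5$.

\begin{lemma}\label{low}
Under \eqref{boot}, $\|H-h\|_{L^2}+\|\bv-\bv^a\|_{L^2}$ is negligible.
\end{lemma}

\begin{proof}
Let $\bd=\bv-\bv^a$, $\bn=(-\nabla H,1)$ and
\[
\mathcal E_0=\frac12\int_{\Omega_t}|\bd|^2-\int_{\R^2}\int_h^Hp^a\,dz .
\]
By \eqref{pa}, $\mathcal E_0\asymp\|\bd\|^2+\|H-h\|^2$. Subtract the two momentum equations
and use $p=0$ on the surface. This gives
\[
\frac12\frac d{dt}\int_{\Omega_t}|\bd|^2
=-\int_{\Omega_t}\bd\cdot(\bd\cdot\nabla_3\bv^a+\mathbf f)
+\int_{\R^2}p^a\,(H_t-\bv^a\cdot\bn)\big|_{z=H}.
\]
Since $p^a=0$ on $z=h$ and $\bv^a$ is divergence free, the last integral equals
\[
\frac d{dt}\int_{\R^2}\int_h^Hp^a\,dz-\int_{\R^2}\int_h^H(\p_t+\bv^a\cdot\nabla_3)p^a\,dz .
\]
By \eqref{pa} and \eqref{res},
$|(\p_t+\bv^a\cdot\nabla_3)p^a|\le C\varpi|z-h|+C|f_0|$. Therefore
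\[
\mathcal E_0'\le C\varpi\,\mathcal E_0+C(\|\mathbf f\|+\|f_0\|)\,\mathcal E_0^{1/2},
\]
and Gronwall's lemma completes the proof.
\end{proof}

\subsection{A high-order estimate}\label{high}

In this subsection $\nabla$ and $\p^\alpha$ are horizontal derivatives at fixed $\zeta$.
The symbols $\nabla_3$ and $\p_z$ denote derivatives in the fluid domain. Let
\[
\N^2=\sum_{1\le|\alpha|\le16}
\Big(\|\p^\alpha H\|^2_{L^2(\R^2)}+\|\p^\alpha\bv\|^2_{L^2(\mathcal S)}\Big).
\]

\begin{lemma}\label{top}
Under \eqref{boot}, we have $\mathfrak a=1+O(\varpi)$ and
$\|\nabla H\|_{H^{15}}+\|(\nabla,\p_\zeta)\bv\|_{H^{15}(\mathcal S)}\lesssim\e^{-C}$, with
$C$ independent of $n$ and $\mu$.
\end{lemma}

\begin{proof}
\emph{Step I: Normal derivatives.} The divergence and curl equations can be solved for
$\p_\zeta\bv$. They give $\p_\zeta\bv=\mathsf M(\zeta,H,\nabla H)\nabla\bv$ with $\mathsf M$
smooth. Moser's inequalities, and induction on the total order and on the number of
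$\zeta$-derivatives, give $\|(\nabla,\p_\zeta)\bv\|_{H^{15}}\lesssim\N$. The trace theorem
applied to $H_t=\bv\cdot\bn$ gives $\|\p^\alpha H_t\|\lesssim\N$ for $1\le|\alpha|\le15$.

\emph{Step II: The pressure.} Write $p=H-z+\pi$. In the fluid domain, $\pi$ has Laplacian
$-\Delta H-|\nabla_3\bv|^2$. It vanishes on the surface, and $\p_z\pi=0$ on the bottom. The
maximum principle and Schauder estimates give $\|\pi\|_{C^4}\lesssim\varpi$. By \eqref{WW},
$H_t$ is then $O(\varpi)$ in $C^5$ and $\bv_t$ is $O(\varpi)$ in $C^3$.

On $\mathcal S$ the equation for $\pi$ has divergence form, with a uniformly positive matrix
$\mathsf B(\zeta,H,\nabla H)$ and right side $g=-H(\Delta H+|\nabla_3\bv|^2)$.
Differentiating it in time and using Schauder estimates again gives
$\|\pi_t\|_{C^2}\lesssim\varpi$. Hence
\begin{equation}\label{taylor}
|\mathfrak a-1|+|\nabla\mathfrak a|+|\mathfrak a_t|\lesssim\varpi .
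\end{equation}
By Step I, $\|\nabla^jg\|\lesssim\N$ for $j\le14$. Put
$\pi_j=\|\nabla^j(\nabla,\p_\zeta)\pi\|$. Poincar\'e's inequality gives $\pi_0\lesssim\N$.
For $1\le j\le15$, differentiate the equation $j$ times horizontally and test it with the
same derivative of $\pi$. This gives
\[
\pi_j\lesssim\|\nabla^{j-1}g\|+\|\nabla\mathsf B\|_\infty\,\pi_{j-1}
+\|(\nabla,\p_\zeta)\pi\|_\infty\|\nabla^j\mathsf B\|\lesssim\N .
\]
The collection
$\W=\big(H,\nabla H,H_t,\bv,(\nabla,\p_\zeta)\bv,(\nabla,\p_\zeta)p\big)$ thus satisfies
\[
\|\W\|_\infty\lesssim1,\qquad \|\nabla\W\|_\infty\lesssim\varpi,\qquad
\|\nabla^j\W\|\lesssim\N\quad(1\le j\le15).
\]
For a smooth function $F$ and $2\le|\alpha|\le16$, the commutator estimate now gives
\begin{equation}\label{moser}
\big\|\p^\alpha F(\zeta,\W)-d_\W F\,\p^\alpha\W\big\|
\lesssim\|\nabla\W\|_\infty\|\nabla^{|\alpha|-1}\W\|\lesssim\varpi\N .
\end{equation}
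For $|\alpha|=1$ the left side is zero.

\emph{Step III: The energy.} For $1\le|\alpha|\le16$ introduce the good unknowns
\[
\dot H=\p^\alpha H,\qquad \dot\bv=\p^\alpha\bv-\zeta\dot H\,\p_z\bv,\qquad
\dot p=\p^\alpha p-\zeta\dot H\,\p_zp .
\]
Step II gives $\|\dot p\|\lesssim\N$. On $\mathcal S$, the momentum and divergence
equations have the forms $\bv_t+F(\zeta,\W)=0$ and $F(\zeta,\W)=0$. Their linearization,
written in the good unknowns, is the linearized Euler system in $\Omega_t$. So
\eqref{moser} and its analogue on the surface give
\begin{align*}
&D_t\dot\bv+\nabla_3\dot p=R_1,\qquad \nabla_3\cdot\dot\bv=R_2 &&\text{in }\Omega_t,\\
&\dot p=\mathfrak a\dot H,\qquad
\dot H_t+\bv_h\cdot\nabla\dot H=\dot\bv\cdot\bn+R_3&&\text{on }z=H,
\end{align*}
and $\dot v_3=0$ on the bottom. Here $D_t$ is the material derivative and
$\|R_i\|_{L^2}\lesssim\varpi\N$. The terms $\dot\bv\cdot\nabla_3\bv$ and
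$\dot H\,\p_z\bv\cdot\bn$ have been included in $R_1$ and $R_3$. Integration by parts gives
\begin{multline*}
\frac12\frac d{dt}\Big(\int_{\Omega_t}|\dot\bv|^2+\int_{\R^2}\mathfrak a\dot H^2\Big)\\
=\int_{\Omega_t}(\dot\bv\cdot R_1+\dot pR_2)
+\int_{\R^2}\Big(\mathfrak a\dot HR_3
+\tfrac12\big(\mathfrak a_t+\dv(\mathfrak a\bv_h)\big)\dot H^2\Big).
\end{multline*}
By \eqref{taylor}, the right side is at most $C\varpi\N^2$. The sum of these energies over
$\alpha$ is comparable to $\N^2$, and initially $\N\lesssim\e^{-1}$. Gronwall's lemma and
Step I finish the proof.
\end{proof}

\subsection{Proof of Theorem \ref{main} for water waves}

Under \eqref{boot}, Lemma~\ref{top} and \eqref{fast} show that $(H-h,\bv-\bv^a)$ is
$O(\e^{-C})$ in $H^{16}$, with $C$ independent of $n$ and $\mu$. By Lemma~\ref{low} it is
negligible in $L^2$. By interpolation it is negligible in $H^8$. Fix $n$ and $\mu$ so large
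that its $H^8$ norm is $O(\e^2)$, and then take $\e$ small.

The same interpolation gives \eqref{boot} with strict inequality at the initial time. By
continuity, \eqref{boot} holds as long as the solution exists. Together with
\eqref{taylor}, it implies the continuation conditions of \cite{WZZZ} for every $m$. So the
smooth solution exists on the whole time interval.

By \eqref{fast} and \eqref{boot}, the physical slope is $O(\varpi)=O(\e^{3/7})$. Also
$\bv_h-u=\nabla\Psi+O(\e)=O(\e^{4/7})$, because $\nabla\Psi$ has weight at least two. By
\eqref{sob} and Lemma~\ref{first}(a), $U=V(t,y,w)+O(\e^{4/7})$ in $\mathcal O$. This proves
\eqref{r1}. In $\mathcal T$, in the original variables, we have $|w|+|y|\lesssim\e^{2/7}$
and $|t|\lesssim\e^{4/7}$. Taylor's formula and $V_w(0)=r$ then give \eqref{r2}. \qed

\section{Painlev\'e Asymptotics for the KP and DP Equations}\label{s5}

\subsection{A stability estimate}

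Let $\mathcal G=(1-\p_x^2)^{-1}$. In the fast variables, \eqref{KP} and \eqref{DP} read
\[
u_t+u^\ell u_x+\mathcal Mu=0,\qquad
u_t+uu_x+\tfrac32\p_x\mathcal G(u^2)+\mathcal Mu=0 .
\]
The skew-adjoint Fourier multiplier $\mathcal M$ is $\p_x^3-\sigma\p_x^{-1}\p_y^2$ in the
first equation and $\mathcal G(3\kappa\p_x-\sigma\p_x^{-1}\p_y^2)$ in the second. The
classical energy method gives unique local solutions in $H^\infty$, which continue while
the $H^3$ norm is bounded; compare \cite{IN}.

Let $U$ be given by Proposition~\ref{approx}. It solves the equation with a residual $f$
that is negligible in $H^3$. For the DP equation this follows from \eqref{DPF}. Put
$d=u-U$. As long as $\|d\|_{H^3}\le1$,
\begin{equation}\label{kpstab}
\frac{\mathrm d}{\mathrm dt}\|d\|_{H^3}\le C\big(\varpi+\|d\|_{H^3}\big)\|d\|_{H^3}+\|f\|_{H^3}.
\end{equation}
Indeed, $\mathcal M$ drops out of the energy identity. After integration by parts, each
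contribution of the transport term either contains a derivative of $U$, which is
$O(\varpi)$ in $L^\infty$, or is at least cubic in $d$.

For the DP equation, the operator $\p_x\mathcal G$ is bounded and skew-adjoint. The only
quadratic term without a derivative of $U$ is a multiple of
\[
\langle\p_x\mathcal G(U\p^\alpha d),\p^\alpha d\rangle
=\tfrac12\langle[\p_x\mathcal G,U]\p^\alpha d,\p^\alpha d\rangle .
\]
The kernel of this commutator is bounded by $\|U_x\|_\infty|x-x'|e^{-|x-x'|}$, so its norm
is $O(\varpi)$. This proves \eqref{kpstab}.

\subsection{Proof of Theorem \ref{main} for the KP and DP equations}

Initially $d=0$. While $\|d\|_{H^3}\le\e$, the growth rate in \eqref{kpstab} is at most
$C\varpi$, so $d$ is negligible in $H^3$. Choose $n$ and $\mu$ so that
$\|d\|_{H^3}=O(\e^2)$. By continuity the solution exists, and obeys this bound, on the
whole time interval. Now \eqref{sob} and Lemma~\ref{first}(a) give
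$u=V(t,y,w)+O(\e^{4/7})$ in $\mathcal O$. Taylor's formula and $V_w(0)=1/\lambda'(u_c)$
give \eqref{r3}. \qed

\appendix

\section{Existence of a Generic Point Catastrophe}\label{appA}

We construct a solution of \eqref{SV} that satisfies Definition~\ref{def}. Put $u=\nabla g$
and $h=1-g_t-\frac12|\nabla g|^2$. Use the partial Legendre transform $x=G_p$, $g=px-G$,
where $G=G(t,y,p)$. Then $u=(p,-G_y)$ and $h=1+G_t-\frac12(p^2+G_y^2)$. With $J=G_{pp}$,
the mass equation becomes
\begin{equation}\label{leg}
JB=(G_{pt}-p+u_2G_{py})^2-h(1+G_{py}^2),\qquad B=G_{tt}+2u_2G_{ty}+(u_2^2-h)G_{yy}.
\end{equation}
On $p=0$ prescribe $G=t^2/2$ and $G_p=\varphi$, where $\varphi$ is the analytic solution of
\[
\varphi_t=\big((1+t)(1+\varphi_y^2)+\tfrac32t-y^2\big)^{1/2},\qquad \varphi(0,y)=0 .
\]
Then $B=1$ on $p=0$. The Cauchy--Kovalevskaya theorem gives an analytic solution of
\eqref{leg}, even in $y$, with $J=\frac32t-y^2$ on $p=0$.

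On $y=0$, differentiation of \eqref{leg} gives
\[
(JB)_p=(G_{pt}-p)(2J_t-3).
\]
At the origin we have $G_{pt}=1$ and $B_p=\varphi_{tt}=\frac54$. The identity and its $t$-
and $p$-derivatives then give
\[
J_p=0,\qquad J_{pt}=-\tfrac32B_p=-\tfrac{15}8,\qquad J_{pp}=2J_{pt}=-\tfrac{15}4 .
\]
So $p\mapsto G_p(0,0,p)$ has a zero of order exactly three. By the normal form theorem for
such functions with parameters \cite[Theorem 7.5.13]{Ho}, there is a smooth change of
variable $w=w(t,y,p)$, with $w(0)=0$ and $w_p(0)=\frac32$, such that
$G_p=\gamma(t,y)+\Theta(t,y)w-\frac k6w^3$. Comparing Taylor coefficients in
$J=w_p(\Theta-\frac k2w^2)$ gives (G2) with $\beta=\frac23$ and $k=\frac{10}9$.

Finally, at the time $t_0=-\eta$, multiply $g$ and $h-1$ by a fixed cutoff that equals $1$
near the origin. Outside any fixed disc about the origin, these data are bounded in every
$H^m$, uniformly as $\eta\to0$. For small $\eta$, local existence and finite speed of
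propagation join the local solution to an exterior solution that is smooth up to $t=0$.
This gives (G1).

\section{The Painlev\'e $\mathrm I^2$ Model}\label{appB}

\begin{proposition}\label{prof}
There is a real function $\U\in C^\infty(\R^2)$ that solves \eqref{PI2} and
\begin{equation}\label{kdv}
\U_T+\U\U_X+\tfrac1{12}\U_{XXX}=0 .
\end{equation}
Let $\varrho=1+|X|^{1/3}+|T|^{1/2}$. On each half-plane $T\le K$ we have
$|\p_X^j\p_T^l\U|\lesssim\varrho^{1-3j-2l}$, and for large $\varrho$ also
$|\p_X^j\p_T^l(\U-\U_0)|\lesssim\varrho^{-6-3j-2l}$. Moreover,
\begin{equation}\label{UX}
|\U_X|\le|T|^{-1}+C|T|^{-9/2}\qquad\text{for }T\le-1 .
\end{equation}
\end{proposition}

\begin{proof}
Let $B$ be a smooth function equal to $\U_0$ for $T\le-1$ and for $|X|\ge1+T_+^{3/2}$. By
homogeneity, $|\p_X^j\p_T^lB|\lesssim\varrho^{1-3j-2l}$ on $T\le K$. Also
$|B_X|\le|T|^{-1}$ for $T\le-1$. We seek $\U=B+W$, where
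\begin{equation}\label{Weq}
W_T+(BW)_X+WW_X+\tfrac1{12}W_{XXX}=F,\qquad F=-B_T-BB_X-\tfrac1{12}B_{XXX}.
\end{equation}
Since $\U_0$ solves the Hopf equation, $|\p_X^j\p_T^lF|\lesssim\varrho^{-8-3j-2l}$.

\emph{Step I: Existence.} Solve \eqref{Weq} with $W=0$ at $T=-n$. Only derivatives of $B$
enter the $H^j$ energy estimates, so local solutions are obtained by truncating $B$ and
passing to the limit. For $T\le-1$, the norms $N_j=\|\p_X^jW\|_{L^2}$ satisfy
\[
N_j'\le\Big(\frac{j+\frac12}{|T|}+C\|W_X\|_\infty\Big)N_j
+C\sum_{i<j}|T|^{-1-\frac32(j-i)}N_i+C|T|^{-\frac{13}4-\frac32j}.
\]
While $\|W_X\|_\infty\le T^{-2}$, induction on $j$ gives
$N_j\lesssim|T|^{-9/4-3j/2}$, because $j+\frac12<\frac94+\frac32j$. This implies
$\|W_X\|_\infty\lesssim|T|^{-9/2}$. So these bounds hold for $T\le-T_1$, with $T_1$
independent of $n$.

For $-T_1\le T\le K$, apply to $W$ the KdV integrals at the levels $L^2$, $H^1$ and $H^2$.
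Only $(BW)_X$ and $F$ contribute to their time derivatives. The densities do not depend
explicitly on $X$, so after integration by parts only derivatives of $B$ remain. The
Gagliardo--Nirenberg and Gronwall inequalities bound $W$ successively in $L^2$, $H^1$ and
$H^2$. This bounds $W_X$, and then every $H^j$ norm, uniformly in $n$.

\emph{Step II: A weighted bound.} The function $Y=XW$ solves
\[
Y_T+(BY)_X+WY_X+\tfrac1{12}Y_{XXX}=XF+BW+W^2+\tfrac14W_{XX}.
\]
For $T\le-1$ we have $|B|\le|X|/(8|T|)+C|T|^{1/2}$. Approximating $X$ by bounded weights,
we obtain
\[
\|Y\|'\le\Big(\frac5{8|T|}+\frac C{T^2}\Big)\|Y\|+C|T|^{-7/4}\qquad(T\le-T_1).
\]
Hence $\|XW\|\lesssim|T|^{-3/4}$ there. The same equation bounds $\|XW\|$ on $[-T_1,K]$.
Letting $n\to\infty$ along a subsequence gives a global solution $\U$ of \eqref{kdv} with
all these bounds. In particular \eqref{UX} holds.

\emph{Step III: The Painlev\'e equation.} Let
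\[
R=X-T\U+\tfrac16\U^3+\tfrac1{24}(\U_X^2+2\U\U_{XX})+\tfrac1{240}\U_{XXXX}.
\]
The function $X-T\U$ solves $f_T+\U f_X+\frac1{12}f_{XXX}=0$. So does the rest of $R$,
which is the variational derivative of a conserved density of \eqref{kdv}.

By interpolation, $\langle X\rangle^{2/3}\p_X^jW\in L^2$ for all $j$. Substituting
$\U=B+W$, we find $R(\cdot,T)\in H^\infty$ and $\|R\|_{L^2}\lesssim|T|^{-5/4}$ as
$T\to-\infty$. The largest term is $(\frac12B^2-T)W$, whose norm is at most
$C|T|\|W\|+C\|XW\|^{2/3}\|W\|^{1/3}$.

On the other hand, $\|R\|'\le\frac12\|\U_X\|_\infty\|R\|$. By \eqref{UX}, this gives
$\|R(T)\|\le C_T|T'|^{1/2}\|R(T')\|$ for $T'\ll T$. Letting $T'\to-\infty$ yields $R=0$.

\emph{Step IV: Pointwise bounds.} For $T\le K$ and large $\varrho$ we have $B=\U_0$ and
$\frac12B^2-T\asymp\varrho^2$. There the equation $R=0$ reads
\[
W=-\frac{\frac12BW^2+\frac16W^3+\frac1{24}(\U_X^2+2\U\U_{XX})+\frac1{240}\U_{XXXX}}
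{\frac12B^2-T}.
\]
Suppose that, for some $m\ge0$, we have
$|\p_X^jW|\lesssim\varrho^{-6-3j}+\varrho^{-m}$ for all $j$. This is true for $m=0$ by
Step I. The identity then gives the same bounds with $m+1$ in place of $m$. Hence
$|\p_X^jW|\lesssim\varrho^{-6-3j}$. The bounds on $T$-derivatives follow from \eqref{Weq}
by induction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} S. Alinhac, Blowup of small data solutions for a quasilinear wave equation in
two space dimensions, \emph{Ann. of Math.} 149 (1999), 97--127; part II, \emph{Acta Math.}
182 (1999), 1--23.

\bibitem{AL} B. Alvarez-Samaniego, D. Lannes, Large time existence for 3D water-waves and
asymptotics, \emph{Invent. Math.} 171 (2008), 485--541.

\bibitem{BT} M. Bertola, A. Tovbis, Universality for the focusing nonlinear Schr\"odinger
equation at the gradient catastrophe point, \emph{Comm. Pure Appl. Math.} 66 (2013),
678--752.

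\bibitem{BCL} J. L. Bona, T. Colin, D. Lannes, Long wave approximations for water waves,
\emph{Arch. Ration. Mech. Anal.} 178 (2005), 373--410.

\bibitem{ChG} S. Chaturvedi, C. Graham, The inviscid limit of viscous Burgers at
nondegenerate shock formation, \emph{Ann. PDE} 9 (2023).

\bibitem{CG} T. Claeys, T. Grava, Universality of the break-up profile for the KdV equation
in the small dispersion limit using the Riemann--Hilbert approach, \emph{Comm. Math. Phys.}
286 (2009), 979--1009.

\bibitem{CV} T. Claeys, M. Vanlessen, The existence of a real pole-free solution of the
fourth order analogue of the Painlev\'e I equation, \emph{Nonlinearity} 20 (2007),
1163--1184.

\bibitem{CL} A. Constantin, D. Lannes, The hydrodynamical relevance of the Camassa--Holm
and Degasperis--Procesi equations, \emph{Arch. Ration. Mech. Anal.} 192 (2009), 165--186.

\bibitem{Du} B. Dubrovin, On Hamiltonian perturbations of hyperbolic systems of
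conservation laws, II: Universality of critical behaviour, \emph{Comm. Math. Phys.} 267
(2006), 117--139.

\bibitem{DGK} B. Dubrovin, T. Grava, C. Klein, On critical behaviour in generalized
Kadomtsev--Petviashvili equations, \emph{Phys. D} 333 (2016), 157--170; arXiv:1510.01580.

\bibitem{DGKM} B. Dubrovin, T. Grava, C. Klein, A. Moro, On critical behaviour in systems
of Hamiltonian partial differential equations, \emph{J. Nonlinear Sci.} 25 (2015),
631--707.

\bibitem{GGM} L. Gassot, P. G\'erard, P. D. Miller, An explicit formula for the solution of
the Benjamin--Ono equation and its applications, arXiv:2610.00770.

\bibitem{GKE} T. Grava, C. Klein, J. Eggers, Shock formation in the dispersionless
Kadomtsev--Petviashvili equation, arXiv:1505.06453.

\bibitem{GP} A. V. Gurevich, L. P. Pitaevskii, Nonstationary structure of a collisionless
shock wave, \emph{Sov. Phys. JETP} 38 (1974), 291--297.

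\bibitem{Ho} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators
I}, 2nd ed., Springer, 1990.

\bibitem{IPTT} M. Ifrim, B. Pineau, D. Tataru, M. A. Taylor, Sharp Hadamard local
well-posedness, enhanced uniqueness and pointwise continuation criterion for the
incompressible free boundary Euler equations, arXiv:2309.05625.

\bibitem{Ig} T. Iguchi, A shallow water approximation for water waves, \emph{J. Math. Kyoto
Univ.} 49 (2009), 13--55.

\bibitem{Il} A. M. Il'in, \emph{Matching of Asymptotic Expansions of Solutions of Boundary
Value Problems}, Amer. Math. Soc., 1992.

\bibitem{IN} R. J. I\'orio, W. V. L. Nunes, On equations of KP-type, \emph{Proc. Roy. Soc.
Edinburgh Sect. A} 128 (1998), 725--743.

\bibitem{LM} B. Lu, P. D. Miller, Universality near the gradient catastrophe point in the
semiclassical sine-Gordon equation, \emph{Comm. Pure Appl. Math.} 75 (2022), 1517--1641.

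\bibitem{Lu} D. Ludwig, Uniform asymptotic expansions at a caustic, \emph{Comm. Pure Appl.
Math.} 19 (1966), 215--250.

\bibitem{MR} N. Masmoudi, F. Rousset, Uniform regularity and vanishing viscosity limit for
the free surface Navier--Stokes equations, \emph{Arch. Ration. Mech. Anal.} 223 (2017),
301--417.

\bibitem{Su} B. I. Suleimanov, Onset of nondissipative shock waves and the
``nonperturbative'' quantum theory of gravitation, \emph{JETP} 78 (1994), 583--587.

\bibitem{WZZZ} C. Wang, Z. Zhang, W. Zhao, Y. Zheng, Local well-posedness and break-down
criterion of the incompressible Euler equations with free boundary, \emph{Mem. Amer. Math.
Soc.} 270 (2021); theorem numbers refer to arXiv:1507.02478.

\bibitem{WZF} Z. Wang, X. Zhou, E. Fan, The Cauchy problem for the Degasperis--Procesi
equation: Painlev\'e asymptotics in transition zones, arXiv:2409.01505.

\end{thebibliography}
\end{document}
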